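\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\nx}{{\mathfrak n}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\UT}{{\mathrm{UT}}}
\newcommand{\Irr}{{\mathrm{Irr}}}
\newcommand{\As}{{\mathsf A}}
\newcommand{\Es}{{\mathsf E}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The number of irreducible characters and coadjoint orbits of a given dimension for the unitriangular group}
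\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the logarithmic asymptotics of the number of irreducible characters of degree $q^e$ of the group $\UT(n,\Fb_q)$, uniformly in $q$, for all $e$ from $n^2/8$ up to the largest possible value. The answer is an explicit concave function whose graph consists of three segments and two parabolic arcs. The same function gives the number of parameters of the coadjoint orbits of dimension $2e$ in characteristic zero. We also find the growth of the sum of the $t$th powers of the character degrees for every $t\geq 0$.
\end{abstract}

\section{Introduction}

No classification of the irreducible characters of the unitriangular group $N=\UT(n,\Fb_q)$, or of its coadjoint orbits, is expected to exist. One can still ask how many of them there are in each dimension. The character degrees of $N$ are exactly the numbers $q^e$ with
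$$0\leq e\leq \mu(n)=\lfloor (n-1)^2/4\rfloor$$
(see \cite{Hu,I1,I2}). Denote by $N_{n,e}(q)$ the number of irreducible characters of degree $q^e$. The study of these numbers goes back to G.~Lehrer \cite{Le}.

Earlier results on $N_{n,e}(q)$ concern small $n$ or the two ends of the range of $e$. I.~M.~Isaacs \cite{I2} treated the two largest degrees, and E.~Marberg \cite{M} treated $e\leq 8$. M.~Y.~Lim \cite{Li1} found the asymptotics in $q$ for large $e$ in terms of $321$-avoiding permutations. For the total number of characters, G.~Higman \cite{H} obtained the lower bound $q^{n^2/12+o(n^2)}$ and the upper bound $q^{n^2/4+o(n^2)}$. The upper exponent was reduced to $1/6$ in \cite{VA} and below $1/6$ in \cite{S}. The paper \cite{Li2} refines the lower bound by means of $3$-noncrossing set partitions.

The theory of C.~Andr\'e \cite{A1,A2} divides the problem into finitely many parts. The dual space $\nx^*$ is a union of basic varieties $V_{D,\vphi}$, and each of them is responsible for its own set of irreducible characters. A.~N.~Panov \cite{P} constructed generators of the field of invariants on every basic variety, and so found the number of parameters of its generic orbits. This does not solve the counting problem, because special orbits may form a larger family than generic ones (see Example \ref{ex1}).

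In this paper we estimate the number of all orbits in a basic variety. The estimate is strong enough to determine $N_{n,e}(q)$ on the logarithmic scale in the whole upper half of the range of $e$. We prove (Theorem \ref{main}) that
$$N_{n,e}(q)=q^{\Psi(e/n^2)\,n^2+o(n^2)}\qquad\mbox{for}\quad n^2/8\leq e\leq\mu(n),$$
where
\begin{equation}\label{Psi}
\Psi(\al)=\left\{\begin{array}{ll}
\frac1{12}, & \frac18\leq\al\leq\frac5{36},\\[2mm]
\frac14-\frac32\al+\frac18\sqrt{8\al-1}, & \frac5{36}\leq\al\leq\frac3{20},\\[2mm]
\frac{5-\sqrt5}{20}-\frac{3-\sqrt5}{2}\,\al, & \frac3{20}\leq\al\leq\frac{4-\sqrt5}{10},\\[2mm]
\frac49-\frac73\al+\frac19\sqrt{12\al-2}, & \frac{4-\sqrt5}{10}\leq\al\leq\frac3{16},\\[2mm]
\frac14-\al, & \frac3{16}\leq\al\leq\frac14.
\end{array}\right.
\end{equation}
The error term is uniform in $e$ and $q$. In particular, the formula holds for $q=2$, where the orbit method is not available. In characteristic zero, $\Psi$ gives the number of parameters of the coadjoint orbits of dimension $2e$ (Corollary \ref{geom}).

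We also prove (Theorem \ref{mom}) that for every $t\geq0$
$$\sum_{\chi\in\Irr(N)}\chi(1)^t=q^{\Phi(t)n^2+o(n^2)},$$
where
\begin{equation}\label{Phi}
\Phi(t)=\left\{\begin{array}{ll}
\dfrac{1+t-t^2}{4(3-2t)}, & 0\leq t\leq\frac{3-\sqrt5}{2},\\[3mm]
\dfrac{1+2t-t^2}{2(7-3t)}, & \frac{3-\sqrt5}{2}\leq t\leq 1,\\[3mm]
t/4, & t\geq1.
\end{array}\right.
\end{equation}
The value $\Phi(0)=1/12$ is the exponent of Higman's lower bound. For $e<n^2/8$ our results are incomplete: we obtain the leading term only when $n\log n\ll e\ll n^2$ (Theorem \ref{small} and Remark \ref{open}).

The proof has two parts. First, we attach a graph $T(D)$ to each basic subset $D$. We show that the number of orbits in $V_{D,\vphi}$ is controlled by the largest triangle-free subgraph of $T(D)$ (Theorem \ref{orb}). Second, we prove an asymptotically sharp inequality between the size of such a subgraph and the degree of the basic character (Theorem \ref{ineq}).

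Several ideas come from earlier work. The order on the roots and the minors are those used in \cite{A2,P}. The choice of orbit representatives follows \cite{VA,GMR}. The role of crossings was shown in \cite{M}, and chains of crossings appear in \cite{Li2}. We use fingerprints in the manner of \cite{KW} and the symmetrization of \cite{MS}. The block construction in the lower bound is a version of Higman's.

\section*{Basic varieties and irreducible characters}

Let $\nx$ be the algebra of strictly upper triangular $n\times n$ matrices over $\Fb_q$, so that $N=1+\nx$. A \emph{root} is a pair $\ga=(i,k)$ with $1\leq i<k\leq n$; this convention is transposed to that of \cite{P}. Let $e_\ga$ be the matrix unit. For $x\in\nx$ and $f\in\nx^*$, we write $x_\ga$ for the matrix entry and put $f_\ga=f(e_\ga)$.

A set $D$ of roots is \emph{basic} if it meets each row and each column at most once. We call its elements \emph{arcs}, and say that $v$ lies \emph{under} the arc $(i,k)$ if $i<v<k$. Put
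$$d(D)=\sum_{(i,k)\in D}(k-i-1).$$
A root $(i,k)$ is \emph{row singular} if $(i,k')\in D$ for some $k'>k$. It is \emph{column singular} if $(i',k)\in D$ for some $i'<i$. There are $d(D)$ roots of each kind. The union of the two sets is the set $S(D)$ of \emph{singular} roots.

Given a map $\vphi:D\to\Fb_q^*$, define $X\in\nx^*$ by $X_\ga=\vphi(\ga)$ for $\ga\in D$ and $X_\ga=0$ otherwise. The \emph{basic variety} $V=V_{D,\vphi}$ consists of the forms $y\mapsto X(byb')$ with $b,b'\in N$. It is known that the basic varieties form a partition of $\nx^*$ and that $|V|=q^{|S(D)|}$ (see \cite{A1,A2,DI}). There are at most $(nq)^n$ of them. Let $k(V)$ denote the number of coadjoint orbits in $V$.

The next lemma is standard \cite{DI,M}. We give the proof to show that it holds for all $q$.

\begin{lemma}\label{super}
The set $\Irr(N)$ is a disjoint union of subsets $\Irr(V)$, indexed by the basic varieties $V=V_{D,\vphi}$, such that

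a) $|\Irr(V)|=k(V)$;

b) $\sum_{\chi\in\Irr(V)}\chi(1)\leq q^{d(D)}$;

c) $\chi(1)\geq q^{|S(D)|-d(D)}$ for all $\chi\in\Irr(V)$.
\end{lemma}

\begin{proof}
Fix a nontrivial additive character $\theta$ of $\Fb_q$. The functions $\theta_f(1+y)=\theta(f(y))$, $f\in\nx^*$, form a basis of the space of functions on $N$. Left and right translations permute them up to scalars, according to the left and right actions of $N$ on $\nx^*$. So the span $M_V$ of the functions $\theta_f$, $f\in V$, is a subbimodule of the regular representation. It is therefore a sum of full isotypic components, and we let $\Irr(V)$ be the corresponding set of characters. Counting the class functions in $M_V$ in two ways gives a).

The forms $y\mapsto X(by)$, $b\in N$, are obtained from $X$ by giving arbitrary values to the column singular coordinates. They span a module $M$ of dimension $q^{d(D)}$ under left translations. The space $M_V$ is a direct sum of $|V|/q^{d(D)}$ right translates of $M$, all isomorphic to $M$. Each $\chi\in\Irr(V)$ thus occurs in $M$, which gives b). Its multiplicity $\chi(1)$ in $M_V$ is a multiple of $|V|/q^{d(D)}$, which gives c).
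\end{proof}

Let $a=(w,v)$ and $b=(u,k)$ be arcs. We say that $a$ \emph{crosses} $b$ if $w<u<v<k$. The crossing is \emph{terminal} if $D$ has no arc $(v,k')$ with $k'>k$. Let $T(D)$ be the set of the roots $(v,k)$ that arise from terminal crossings.

We regard $T(D)$ as a graph on $\{1,\ldots,n\}$. An arc is determined by its right end, so we may also regard $T(D)$ as a graph on $D$, whose edges are the terminal crossings $(a,b)$. Denote by $\tau(D)$ the greatest number of edges in a triangle-free subgraph of $T(D)$.

The roots of $T(D)$ are column singular and not row singular. Hence
\begin{equation}\label{TS}
|T(D)|\leq |S(D)|-d(D).
\end{equation}

\section*{Leading roots and the number of orbits in a basic variety}

Order the roots as follows: $(i,k)\succ(i',k')$ if $i<i'$, or if $i=i'$ and $k>k'$. Let $\nx_\ga$ be the span of all $e_\beta$ with $\beta\succeq\ga$, and let $\nx_\ga^+$ be the span of all $e_\beta$ with $\beta\succ\ga$. Then
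\begin{equation}\label{ideal}
\nx\,\nx_\ga+\nx_\ga\nx\subset\nx_\ga^+.
\end{equation}
For $f\in\nx^*$, put $\nx_f=\{x\in\nx:\ f([x,\nx])=0\}$. We call $\ga$ a \emph{leading root} of $f$ if $\nx_f$ meets $e_\ga+\nx_\ga^+$. Denote the set of leading roots by $\La(f)$.

\begin{lemma}\label{lead}
a) The set $\La(f)$ depends only on the coadjoint orbit of $f$. Whether $\ga\in\La(f)$ depends only on the restriction of $f$ to $\nx_\ga^+$.

b) Every coadjoint orbit contains a form $f$ such that $f_\ga=0$ for all $\ga\notin\La(f)$.

c) Let $\ga=(i,k)$, and let $f$ and $f'$ agree on $\nx_\ga^+$. If the roots $(i,j)$ and $(j,k)$ belong to $\La(f)\cap\La(f')$ for some $j$, then $f_\ga=f'_\ga$.
\end{lemma}

\begin{proof}
\textbf{a)} Both statements follow from (\ref{ideal}).

\textbf{b)} Suppose that $\ga\notin\La(f)$, and let $c\in\Fb_q$. The form $x\mapsto cx_\ga$ on $\nx_\ga$ vanishes on $\nx_\ga\cap\nx_f$. Hence there is $z\in\nx$ with $f([z,x])=cx_\ga$ for all $x\in\nx_\ga$. Put $g=1+z$. For $x\in\nx_\ga$, we get
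$$f(gxg^{-1})-f(x)=f([z,xg^{-1}])=cx_\ga.$$
So we can make $f_\ga$ zero within the orbit without changing $f$ on $\nx_\ga^+$. It remains to do this for all roots outside $\La(f)$ in decreasing order.

\textbf{c)} Put $\al=(i,j)$ and $\beta=(j,k)$. The matrices of $\nx_\al$ have no nonzero rows below the $i$th, and those of $\nx_\beta$ have none below the $j$th. It follows that
$$[\nx_\al^+,\nx_\beta]+[\nx_\al,\nx_\beta^+]\subset\nx_\ga^+.$$
Choose $x,y\in\nx_f$ and $x',y'\in\nx_{f'}$ with $x,x'\in e_\al+\nx_\al^+$ and $y,y'\in e_\beta+\nx_\beta^+$. We have
$$[x,y]=[x',y]-[x'-x,y].$$
The form $f'$ vanishes on the first term on the right. The second term lies in $\nx_\ga^+$, so $f'$ takes the same value on it as $f$, and this value is zero. Thus $f'([x,y])=0=f([x,y])$. Since $[x,y]\in e_\ga+\nx_\ga^+$, we obtain $f_\ga=f'_\ga$.
\end{proof}

\begin{lemma}\label{basic}
Let $f\in V=V_{D,\vphi}$.

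a) If $\ga\notin S(D)$, then $f_\ga$ is determined by $V$ and the restriction of $f$ to $\nx_\ga^+$.

b) $\La(f)\cap S(D)\subset T(D)$.
\end{lemma}

\begin{proof}
\textbf{a)} Let $\ga=(i,k)$. Consider the corner $(f_{uv})_{u\leq i,\,v\geq k}$. It is obtained from the same corner of $X$ by multiplying on both sides by unitriangular matrices. Let $I'$ and $J'$ be the sets of rows and columns of the arcs $(u,v)$ with $u<i$, $v>k$. Put $I=I'\cup\{i\}$ and $J=J'\cup\{k\}$.

As $\ga$ is not singular, the corner of $X$ is supported on $I\times J$. So the $I\times J$ minor of $f$ equals that of $X$. In the same way, the $I'\times J'$ minor of $f$ equals that of $X$, and it is not zero. The second minor is, up to sign, the cofactor of $f_\ga$ in the first. All other entries of the first minor correspond to roots $\succ\ga$. This proves a).

\textbf{b)} After conjugation we may assume that $f(y)=X(by)$ for some $b\in N$. Let $\ga\in\La(f)\cap S(D)$, and take $x\in\nx_f\cap(e_\ga+\nx_\ga^+)$.

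Suppose that $\ga=(u,v)$ is row singular, so that $(u,k)\in D$ with $k>v$. Take $z=e_{vk}$. The rows of $x$ below the $u$th are zero. Therefore $zx=0$ and
$$f(xz)=X_{uk}(bx)_{uv}=X_{uk}\ne0.$$
This contradicts $x\in\nx_f$.

Thus $\ga$ is column singular and not row singular. Write $\ga=(v,k)$, where $(u,k)\in D$ and $u<v$. Take $z=b^{-1}e_{uv}$. Then $f(zx)=X(e_{uv}x)=X_{uk}\ne0$. Hence
$$X(bxb^{-1}e_{uv})=f(xz)=f(zx)\ne0.$$
The matrix $bxb^{-1}e_{uv}$ is supported on the places $(w,v)$ with $w<u$. So one of these places is an arc, and $\ga\in T(D)$.
\end{proof}

We will use the triangle removal lemma \cite{RS}: for every $\eta>0$ there is $\eps>0$ such that a graph on $n$ vertices with at most $\eps n^3$ triangles can be made triangle-free by deleting at most $\eta n^2$ edges.

\begin{theorem}\label{orb}
1) $k(V_{D,\vphi})\leq q^{|T(D)|}$.

2) For every $\eta>0$ there is a constant $C$, depending only on $\eta$, such that
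$$k(V_{D,\vphi})\leq C^n q^{\tau(D)+2\eta n^2}$$
for all $n$, $q$, $D$ and $\vphi$.
\end{theorem}

\begin{proof}
Choose a representative $f$ in each orbit of $V$ as in Lemma \ref{lead} b). For a subset $J\subset\{1,\ldots,n\}$, the \emph{fingerprint} of $f$ is the pair consisting of $J$ and the set of roots of $\La(f)$ having an end in $J$. Call $j$ a \emph{middle point} of the root $(i,k)$ if $(i,j),(j,k)\in\La(f)$. The set $\Gamma$ of the roots that have a middle point in $J$ is determined by the fingerprint. Put
$$H(f)=(\La(f)\cap T(D))\setminus\Gamma.$$

We claim that there are at most $q^m$ representatives with a given fingerprint and with $|H(f)|\leq m$. Attach to $f$ the word formed by the values $f_\ga$, $\ga\in H(f)$, listed in decreasing order of the roots. Let $f\ne f'$ be two such representatives, and let $\ga$ be the greatest root at which they differ.

By Lemma \ref{lead} a), the sets $\La(f)$ and $\La(f')$ contain the same roots $\succeq\ga$. By the choice of representatives, $\ga$ lies in both. Lemma \ref{basic} gives $\ga\in T(D)$, and Lemma \ref{lead} c) gives $\ga\notin\Gamma$. So the two words differ in the same position, the one that corresponds to $\ga$. Thus neither word is an initial segment of the other. A set of words of length at most $m$ with this property has at most $q^m$ elements, and the claim follows.

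Taking $J=\varnothing$, we obtain 1).

To prove 2), take $\eps\leq\eta$ from the removal lemma, and take $s$ with $(1-\eps)^s\leq\eps$. Fix $f$, and let $J$ be formed by $s$ independent uniformly random indices. A root with at least $\eps n$ middle points lies outside $\Gamma$ with probability at most $\eps$. So we can choose $J$, depending on $f$, such that $H(f)$ contains at most $\eps n^2$ roots of this kind.

If $i<j<k$ is a triangle in $H(f)$, then $j$ is a middle point of $(i,k)$. Hence the remaining roots of $H(f)$ form a graph with at most $\eps n^3$ triangles. By the removal lemma,
$$|H(f)|\leq\tau(D)+2\eta n^2.$$
The number of fingerprints with $|J|\leq s$ is at most $(n+1)^s2^{sn}$. Together with the claim, this proves 2).
\end{proof}

\section*{An extremal problem for basic subsets}

In this section $0\leq t\leq1$ and $\ka=1-t$. For $x,y\in\Rb^5$, put
$$\langle x,y\rangle=\sum_{|i-j|=1}x_iy_j-\ka\sum_i x_iy_i,\qquad \As(x)=\sum_i x_ix_{i+1},\qquad \Es(x)=\frac12\sum_i x_i^2.$$
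Then $\frac12\langle x,x\rangle=\As(x)-\ka\Es(x)$. Let $\Sigma$ be the simplex of nonnegative vectors in $\Rb^5$ with sum $1$.

\begin{lemma}\label{form}
a) The maximum of $\As-\ka\Es$ on $\Sigma$ equals $\Phi(t)$.

b) For every $\al\in[\frac18,\frac14]$ there are $t\in[0,1]$ and $x\in\Sigma$ such that
$$\Es(x)=\al,\qquad \As(x)-\Es(x)=\Phi(t)-t\al=\Psi(\al).$$
\end{lemma}

\begin{proof}
\textbf{a)} Take a maximum point $x$ whose support has the least size $\ell$. Closing a gap in the support does not decrease $\As$, so we may assume that the support is an interval. On the support we have
\begin{equation}\label{stat}
x_{i-1}+x_{i+1}-\ka x_i=\langle x,x\rangle,
\end{equation}
where $x_0=x_6=0$.

The vector $z=(1,1,0,-1,-1)$ satisfies $\langle z,z\rangle=4-4\ka\geq0$. If $\ell=5$, we could move along $z$ to a maximum point with smaller support. So $\ell\leq4$. The reflection of $x$ in the middle of its support also satisfies (\ref{stat}). If it differed from $x$, the form would be constant on the line through these two points, and we could again reduce the support. So $x$ is symmetric.

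For $\ell=1$ and $\ell=2$, the value of $\langle x,x\rangle$ is $-\ka$ and $(1-\ka)/2$. For $\ell=3$ and $\ell=4$, equations (\ref{stat}) give
$$x^{(3)}=\frac{(1+\ka,\,2+\ka,\,1+\ka,\,0,\,0)}{4+3\ka},\qquad x^{(4)}=\frac{(\ka,\,1+\ka,\,1+\ka,\,\ka,\,0)}{2+4\ka},$$
with the values
$$c_3=\frac{2-\ka^2}{4+3\ka},\qquad c_4=\frac{1+\ka-\ka^2}{2+4\ka}.$$
We have $c_3\geq(1-\ka)/2$, and $c_3-c_4$ has the sign of $\ka(1-\ka-\ka^2)$. Thus the maximum of $\As-\ka\Es$ is $\frac12\max(c_3,c_4)=\Phi(t)$.

\textbf{b)} Put $g=(\sqrt5-1)/2$. Consider the following five families in $\Sigma$:

1) $\ka=1$, the segment from $\frac1{12}(1,3,4,3,1)$ to $x^{(4)}$;

2) the points $x^{(4)}$, where $\ka$ decreases from $1$ to $g$;

3) $\ka=g$, the segment from $x^{(4)}$ to $x^{(3)}$;

4) the points $x^{(3)}$, where $\ka$ decreases from $g$ to $0$;

5) $\ka=0$, the segment from $x^{(3)}$ to $(\frac12,\frac12,0,0,0)$.

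\noindent
The two ends of each segment satisfy (\ref{stat}) on the union of their supports, with the right side $2\Phi(t)$. So all these families consist of maximum points, and on them $\As-\Es=\Phi(t)-t\Es$. The values of $\Es$ at the successive ends are
$$\frac18,\quad\frac5{36},\quad\frac3{20},\quad\frac{4-\sqrt5}{10},\quad\frac3{16},\quad\frac14.$$
On the three segments we get the linear pieces of (\ref{Psi}).

For $x=(u,\frac12-u,\frac12-u,u,0)$ in family 2), we have $\As=\frac14-u^2$ and $u=\frac14(1-\sqrt{8\Es-1})$. For $x=(\frac{1-u}2,u,\frac{1-u}2,0,0)$ in family 4), we have $\As=u(1-u)$ and $u=\frac13(1+\sqrt{12\Es-2})$. This gives the other two pieces.
\end{proof}

The arcs of $D$ join the indices $1,\ldots,n$ into disjoint increasing \emph{paths}. Let $r_A$ be the number of vertices of a path $A$; a path with $r$ vertices is an \emph{$r$-path}. We identify a $2$-path with its arc. In the next two lemmas, all paths have at least two vertices, and $H$ is a fixed triangle-free subgraph of $T(D)$.

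For distinct paths $A$ and $B$, we use the following notation:

i) $h(A,B)$ is the number of edges of $H$ between the arcs of $A$ and the arcs of $B$;

ii) $\iota(A,B)$ is the number of vertices of $A\cup B$ that lie under an arc of the other path;

iii) $\delta(A,B)=r_A+r_B-2-\iota(A,B)$.

\noindent
The least and the greatest vertices of $A\cup B$ lie under no arc of $A$ or $B$. So $\delta(A,B)\geq0$ is the number of the other vertices with this property. Summing over unordered pairs of paths, we have
\begin{equation}\label{sums}
|H|=\sum h(A,B),\qquad d(D)=\sum\iota(A,B).
\end{equation}

\begin{lemma}\label{pair}
We have $h(A,B)\leq\min(r_A,r_B)$ and $2h(A,B)\leq r_A+r_B-2$. If the second inequality is an equality, then $r_A$ and $r_B$ are even, and the first arcs of $A$ and $B$ are adjacent in $H$.
\end{lemma}

\begin{proof}
To the edge formed by arcs $a=(w,v)$ and $b=(u,k)$, where $w<u<v<k$, we attach the pair $\{u,v\}$. It consists of two consecutive vertices of $A\cup B$, one from each path. Both are counted by $\iota(A,B)$.

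These pairs are disjoint. Indeed, suppose that $v$ belongs to two of them, and let $b$ be the arc of the other path over $v$. Then the arc ending at $v$ crosses $b$, and $b$ crosses the arc starting at $v$. So the first crossing is not terminal. This proves both inequalities.

In the case of equality, the pairs cover all vertices of $A\cup B$ except the least and the greatest. Write the vertices in increasing order as a word in the letters $A$ and $B$, and assume that the first pair reads $BA$. Then the least vertex is in $A$, and the first pair belongs to an edge between the first arcs.

Two successive pairs cannot read $BA\,BA$ or $AB\,AB$, since the first of the two crossings would not be terminal. The greatest vertex is the right end of the arc that starts at the first vertex of the last pair. So the word is
\begin{equation}\label{word}
A\ BA\ AB\ \ldots\ BA\ B\qquad\mbox{or}\qquad A\ BA\ AB\ \ldots\ AB\ A.
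\end{equation}
In both cases, each letter occurs an even number of times.
\end{proof}

Call two paths \emph{linked} if both are $r$-paths with the same $r\in\{2,4\}$ and $h=r-1$. Their first arcs are then adjacent in $H$. Hence no three paths are pairwise linked.

\begin{lemma}\label{triple}a) Let $a$ and $b$ be linked $2$-paths, and let $C$ be another path. There is $j=j(C)\in\{0,1,2\}$ such that
$$h(a,C)+h(b,C)\leq\min(2+j,\ r_C-1),\qquad \delta(a,C)+\delta(b,C)\geq j.$$
If $j=2$, then both $\delta(a,C)$ and $\delta(b,C)$ are positive.

b) Let $A$ and $B$ be linked $4$-paths, and let $c$ be a $2$-path. Then either $h(c,A)+h(c,B)\leq2$, or this sum equals $3$ and $\delta(c,A)+\delta(c,B)\geq1$.
\end{lemma}

\begin{proof}
\textbf{a)} We may assume that $a$ crosses $b$. No arc of $C$ is adjacent to both $a$ and $b$, so the sum is at most $r_C-1$.

An arc of $C$ adjacent to a $2$-path lies over its left end or over its right end. There is at most one such arc on each side. Let $j$ be the number of sides on which both $a$ and $b$ have an adjacent arc of $C$. Then the sum is at most $2+j$.

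If this happens on the left, the two arcs are different. The right end of the one adjacent to $a$ is then an inner vertex of $C$ lying to the left of $b$, so $\delta(b,C)\geq1$. If it happens on the right, we get $\delta(a,C)\geq1$ in the same way.

\textbf{b)} Denote the arcs of $A$ and $B$ by $a_1,a_2,a_3$ and $b_1,b_2,b_3$. By (\ref{word}), up to exchanging $A$ and $B$, the graph $H$ contains the edges $a_1b_1$, $b_1a_3$ and $a_3b_3$.

Suppose that the sum is at least $3$. Then $c$ is adjacent to two arcs of one of the paths. These arcs are not consecutive, because the crossings are terminal. So they are the first and the third. As $H$ is triangle-free, $c$ is not adjacent to the first or the third arc of the other path. Thus the sum equals $3$, and $c$ is adjacent to the middle arc of the other path. One end of this arc does not lie under $c$, which gives $\delta\geq1$.
\end{proof}

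\begin{theorem}\label{ineq}
For every basic subset $D$ and every $0\leq t\leq1$,
$$(1-t)\,\tau(D)+t\,d(D)\leq\Phi(t)\,(n+1)^2.$$
\end{theorem}

\begin{proof}
Join the isolated indices in pairs by new arcs, adding the index $n+1$ if necessary. This does not decrease $d(D)$, and terminal crossings remain terminal. So it suffices to prove the inequality with $n$ in place of $n+1$ when there are no isolated indices. Take $H$ with $|H|=\tau(D)$.

For distinct paths, put $W(A,B)=\ka h(A,B)+t\iota(A,B)$. On the diagonal, define $h(A,A)=r_A-2$ and $\iota(A,A)=2r_A-2$ if $r_A\in\{2,4\}$, and $h(A,A)=\iota(A,A)=0$ otherwise. Define $W(A,A)$ by the same formula. For nonnegative weights $x_A$ with $\sum r_Ax_A=n$, consider
$$Q(x)=\sum_{A,B}x_Ax_BW(A,B).$$
If all $x_A=1$, then (\ref{sums}) gives $Q\geq2(\ka|H|+t\,d(D))$. We will show that $Q(x)\leq2\Phi(t)n^2$ for all $x$.

\medskip\noindent
\textbf{1) Symmetrization.} Let $A$ and $B$ be $r$-paths, $r\in\{2,4\}$, that are not linked. Then $W(A,B)\leq W(A,A)=W(B,B)$. So $Q$ is convex when $x_A+x_B$ and the other weights are fixed, and we can make $x_A$ or $x_B$ zero without decreasing $Q$.

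Repeat this step, and discard the paths of weight zero. There remain at most two $2$-paths $a,b$ and at most two $4$-paths $A,B$. If two paths of the same length $2$ or $4$ remain, they are linked. Name them so that $x_a\geq x_b$ and $x_A\geq x_B$, giving the weight zero to a missing path. If $b$ is missing, put $j(C)=0$ for all $C$.

We will attach to each path $C$ a nonnegative vector $v_C\in\Rb^5$ with sum $r_C$ in such a way that
\begin{equation}\label{dom}
Q(x)\leq\sum_{C,C'}x_Cx_{C'}\langle v_C,v_{C'}\rangle.
\end{equation}
The right side equals $\langle y,y\rangle$, where the vector $y=\sum x_Cv_C$ has sum $n$. So the theorem will follow from Lemma \ref{form} a).

For two vectors $v$ and $v'$, write $\langle v,v'\rangle=\ka\hat h+t\hat\iota$, where
$$\hat\iota=\sum_{|i-j|=1}v_iv'_j,\qquad \hat h=\hat\iota-\sum_iv_iv'_i.$$
In both cases below, we set
$$v_a=(0,1,1,0,0),\qquad v_b=(0,0,1,1,0),$$
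and we attach $v_3=(0,1,1,1,0)$ to every $3$-path. The values of $(\hat h,\hat\iota)$ are $(0,2)$ for $v_a$ or $v_b$ with itself, $(1,2)$ for $v_a$ with $v_b$, $(1,3)$ for $v_a$ or $v_b$ with $v_3$, and $(1,4)$ for $v_3$ with itself. By Lemma \ref{pair}, we have $W(C,C')\leq\langle v_C,v_{C'}\rangle$ whenever $r_C,r_{C'}\leq3$.

In steps 2) and 3) we define the other vectors and check three statements:

\smallskip
(I) $W(C,C')\leq\langle v_C,v_{C'}\rangle$ if $r_C,r_{C'}\geq3$.

(II) If $r_C\geq5$, then $W(a,C)\leq\langle v_a,v_C\rangle$, and, if $b$ is present,
$$W(a,C)+W(b,C)\leq\langle v_a+v_b,v_C\rangle.$$

(III) With $L=\min(2\ka,1)$, we have
$$\langle v_a,v_A\rangle=\langle v_b,v_B\rangle=2\ka+4t,\qquad \langle v_a,v_B\rangle=\langle v_b,v_A\rangle=2\ka+4t-L.$$

\noindent
For (II) we use the following consequences of Lemmas \ref{pair} and \ref{triple} a), where $r=r_C$ and $j=j(C)$:
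\begin{equation}\label{ab}
W(a,C)\leq2\ka+tr,\qquad W(a,C)+W(b,C)\leq\ka(2+j)+t(2r-j).
\end{equation}

\medskip\noindent
\textbf{2) The case $t\leq\ka$.} Put $v_B=(0,1,1,1,1)$. To a $5$-path $C$ with $j(C)=2$ we attach $w=(1,1,1,1,1)$. To any other path with $k+2$ vertices, $k\geq2$, including $A$, we attach
$$u_k=(1,\,k/2,\,k/2,\,1,\,0).$$
The values of $(\hat h,\hat\iota)$ are as follows.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc}
 & u_k & v_B & w\\ \hline
v_a & (2,\ k+2) & (1,3) & (2,4)\\
v_b & (\frac k2,\ k+1) & (2,4) & (2,4)\\
v_3 & (1+\frac k2,\ 2+\frac{3k}2) & (2,5) & (3,6)\\
u_{k'} & (k+k'-2,\ k+k'+\frac{kk'}2) & (2+\frac{k'}2,\ 3+\frac{3k'}2) & (k'+1,\ 2k'+3)\\
v_B & & (2,6) & (3,7)\\
w & & & (3,8)
\end{array}$$

Consider the last four rows. We have $\iota\leq r_C+r_{C'}-2\leq\hat\iota$ in all of them. By Lemma \ref{pair}, $2h\leq r_C+r_{C'}-2$, and the inequality is strict if one of the lengths is odd. This gives $h\leq\hat h$, except for the pairs $(u_2,u_2)$ and $(v_B,v_B)$. These occur only on the diagonal, where $h=2=\hat h$. So (I) holds. The first two rows give (III).

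If $v_C=w$, then $\delta(a,C),\delta(b,C)\geq1$. So $W(a,C)$ and $W(b,C)$ are at most $2\ka+4t$, and (II) holds. If $v_C=u_k$, then $\langle v_a,v_C\rangle=2\ka+tr$, and (\ref{ab}) gives
$$\langle v_a+v_b,v_C\rangle-W(a,C)-W(b,C)\geq\ka(k/2-j)+t(j-1).$$
The right side is nonnegative for $j=0$ since $t\leq\ka$, for $j=1$ since $k\geq2$, and for $j=2$ since then $k\geq4$. This proves (II).

\medskip\noindent
\textbf{3) The case $t>\ka$.} Put $v_B=(0,2,2,0,0)$. To any other $r$-path with $r\geq4$, including $A$, we attach the vector
$$(0,\ r/2-2,\ r/2,\ 2,\ 0).$$
Each of these vectors, including $v_B$, has the form $(0,p,r/2,p',0)$ with $p+p'=r/2$. The values of $(\hat h,\hat\iota)$ for such a vector with $v_a$, $v_b$ and $v_3$ are
$$(p',\ r),\qquad(p,\ r),\qquad(r/2,\ 3r/2).$$
This gives (III). With Lemma \ref{pair}, it also gives (I) when one of the paths is a $3$-path.

For two paths with $r=k+2\geq4$ and $r'=k'+2\geq4$ vertices, we have $\hat\iota=rr'/2$ and $\hat h\geq0$. Since $rr'/2-(r+r'-2)=kk'/2$ and $t>\ka$, we get
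$$\langle v_C,v_{C'}\rangle-W(C,C')\geq\ka\,(kk'/2+\hat h-h).$$
If $(k,k')\ne(2,2)$, then $h\leq\lfloor(k+k')/2\rfloor+1\leq kk'/2$. If $k=k'=2$, then either $C=C'$ and $h=2$, or $\{C,C'\}=\{A,B\}$ and $\hat h=4$. This proves (I).

Finally, if $r=r_C\geq5$, then $\langle v_a,v_C\rangle=2\ka+tr$, and (\ref{ab}) gives
$$\langle v_a+v_b,v_C\rangle-W(a,C)-W(b,C)\geq\ka(r/2-2)+(t-\ka)j\geq0.$$
This proves (II).

\medskip\noindent
\textbf{4) Proof of (\ref{dom}).} Since $x_a\geq x_b$, statement (II) implies
$$x_aW(a,C)+x_bW(b,C)\leq\langle x_av_a+x_bv_b,\,v_C\rangle\qquad\mbox{for}\quad r_C\geq5.$$
In view of (I), it remains to compare the terms formed by $c\in\{a,b\}$ and $C\in\{A,B\}$. Put
$$l_{cC}=2\ka+4t-W(c,C)=\ka(2-h(c,C))+t\,\delta(c,C)\geq0.$$
By Lemma \ref{triple}, the sum of every complete row and every complete column of the matrix $(l_{cC})$ is at least $\min(2\ka,\ka+t)=L$. Write $x_a=x_b+\xi$ and $x_A=x_B+\xi'$ with $\xi,\xi'\geq0$. Then
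\begin{align*}
\sum x_cx_C\,l_{cC}&\geq x_bx_B(l_{aA}+l_{aB}+l_{bA}+l_{bB})+\xi x_B(l_{aA}+l_{aB})+\xi'x_b(l_{aA}+l_{bA})\\
&\geq L\,(2x_bx_B+\xi x_B+\xi'x_b)=L\,(x_ax_B+x_bx_A).
\end{align*}
Here every term that involves a missing path has coefficient zero. By (III), this is the required inequality.
\end{proof}

\section*{Characters and orbits of a given dimension}

In this section, $o(n^2)$ denotes a quantity whose ratio to $n^2$ tends to zero as $n\to\infty$, uniformly in $q$, in $e$, in $t\in[0,1]$ and in $\al\in[\frac18,\frac14]$.

\begin{prop}\label{upper}
For $0\leq t\leq1$, we have $\sum_{\chi\in\Irr(N)}\chi(1)^t\leq q^{\Phi(t)n^2+o(n^2)}$.
\end{prop}

\begin{proof}
By Lemma \ref{super} and H\"older's inequality,
$$\sum_{\chi\in\Irr(V)}\chi(1)^t\leq k(V)^{1-t}q^{t\,d(D)}.$$
By Theorems \ref{orb} and \ref{ineq}, the right side is at most $C^nq^{\Phi(t)(n+1)^2+2\eta n^2}$, where $\eta>0$ is arbitrary and $C$ depends only on $\eta$. It remains to sum over at most $(nq)^n$ basic varieties.
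\end{proof}

\begin{lemma}\label{blocks}
Let $d_1,\ldots,d_k$ be nonnegative integers with sum $n$. Put
$$A=\sum d_id_{i+1},\qquad E=\sum\binom{d_i}2.$$
Then $\sum_{e\leq E}N_{n,e}(q)\,q^{2e}\geq q^{A+E}$.
\end{lemma}

\begin{proof}
Cut the matrices into blocks of sizes $d_1,\ldots,d_k$. Let $\nx_1$ (respectively, $\nx_2$) be the ideal formed by the blocks $(i,j)$ with $j\geq i+1$ (respectively, $j\geq i+2$). The group $N/(1+\nx_2)$ has order $q^{A+E}$, and its subgroup $(1+\nx_1)/(1+\nx_2)$ is abelian of index $q^E$. So the degrees of its irreducible characters are at most $q^E$, and the sum of their squares is $q^{A+E}$.
\end{proof}

The annihilator of $\nx_2$ is the closure of a basic cell. In characteristic zero, its generic orbits are among those described in \cite{P}. The next theorem shows that these block quotients, with at most five blocks, already give the correct exponent.

\begin{theorem}\label{main}
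For $n^2/8\leq e\leq\mu(n)$ and all prime powers $q$,
$$\log_qN_{n,e}(q)=\Psi(e/n^2)\,n^2+o(n^2).$$
\end{theorem}

\begin{proof}
\textbf{1)} By Proposition \ref{upper}, for all $e$ and all $t\in[0,1]$,
\begin{equation}\label{ub}
\log_qN_{n,e}(q)\leq\Phi(t)n^2-te+o(n^2).
\end{equation}
Choosing $t$ for $\al=e/n^2$ as in Lemma \ref{form} b), we obtain the upper bound.

\textbf{2)} Let $\al\in[\frac18,\frac14]$. We show that there is an integer $e_1=\al n^2+o(n^2)$ such that
$$\log_qN_{n,e_1}(q)\geq\Psi(\al)n^2-o(n^2).$$
Take $t$ and $x$ from Lemma \ref{form} b), and apply Lemma \ref{blocks} with $d_i=nx_i+O(1)$. Then $E=\al n^2+O(n)$ and $A-E=\Psi(\al)n^2+O(n)$. The sum in Lemma \ref{blocks} has at most $n^2$ terms. So for some $e_1\leq E$,
$$\log_qN_{n,e_1}(q)\geq\Psi(\al)n^2+2(E-e_1)-o(n^2).$$
On the other hand, (\ref{ub}) gives
$$\log_qN_{n,e_1}(q)\leq\Psi(\al)n^2+t(E-e_1)+o(n^2).$$
Since $t\leq1$, it follows that $E-e_1=o(n^2)$, as required.

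\textbf{3)} Fix a small $\eps>0$. If $e\geq(\frac14-\eps)n^2$, then $\Psi(e/n^2)\leq\eps$, and we use the bound $N_{n,e}(q)\geq1$. Otherwise, put
$$n_2=\lceil\eps n\rceil,\qquad n_1=n-n_2,\qquad \al_1=(e-\eps^2n^2/8)/n_1^2.$$
For large $n$, we have $\al_1\in[\frac18,\frac14]$ and $\al_1=e/n^2+O(\eps)$. Apply step 2) to $n_1$ and $\al_1$. The resulting integer $e_1$ satisfies $e-e_1=\eps^2n^2/8+o(n^2)$. So $0\leq e-e_1\leq\mu(n_2)$, and $N_{n_2,e-e_1}(q)\geq1$.

The group $\UT(n_1,\Fb_q)\times\UT(n_2,\Fb_q)$ is a quotient of $N$. Hence $N_{n,e}(q)\geq N_{n_1,e_1}(q)$. As $\Psi$ is Lipschitz, we get
$$\log_qN_{n,e}(q)\geq(\Psi(e/n^2)-O(\eps))\,n^2-o(n^2).$$
Since $\eps$ is arbitrary, the theorem is proved.
\end{proof}

\begin{theorem}\label{mom}
For every fixed $t\geq0$, uniformly in $q$,
$$\log_q\sum_{\chi\in\Irr(N)}\chi(1)^t=\Phi(t)\,n^2+o(n^2).$$
\end{theorem}

\begin{proof}
Let $t\leq1$. The upper bound is Proposition \ref{upper}. For the lower bound, take a maximum point $x$ from Lemma \ref{form} a) and apply Lemma \ref{blocks} with $d_i=nx_i+O(1)$. We obtain
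$$\sum_{e\leq E}N_{n,e}(q)\,q^{te}\geq q^{A+E-(2-t)E}=q^{\Phi(t)n^2+O(n)}.$$
For $t\geq1$, the sum lies between $q^{t\mu(n)}$ and $q^{(t-1)\mu(n)}\sum\chi(1)$. So the statement follows from the case $t=1$.
\end{proof}

Now let $K$ be an algebraically closed field of characteristic zero. Denote by $\Omega_{n,e}$ the union of all coadjoint orbits of $\UT(n,K)$ of dimension $2e$. The number of parameters of these orbits is $\dim\Omega_{n,e}-2e$.

\begin{cor}\label{geom}
For $n^2/8\leq e\leq\mu(n)$,
$$\dim\Omega_{n,e}-2e=\Psi(e/n^2)\,n^2+o(n^2).$$
\end{cor}

\begin{proof}
The variety $\Omega_{n,e}$ is defined over $\mathbb Z$ by the condition that the form $f([x,y])$ has rank $2e$. Fix a prime $p>n$ for which its reduction has the same dimension. For $q=p^r$, the orbit method \cite{K} gives
$$|\Omega_{n,e}(\Fb_q)|=q^{2e}N_{n,e}(q).$$
By the Lang--Weil estimate, $\dim\Omega_{n,e}=\limsup_{r}\log_q|\Omega_{n,e}(\Fb_q)|$. It remains to apply Theorem \ref{main}, which is uniform in $q$.
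\end{proof}

For small degrees, the same lemmas give the leading term.

\begin{theorem}\label{small}
For $0\leq e\leq\mu(n)$ and $n\geq2$, with absolute implied constants,
$$e-O(n+e^2/n^2)\ \leq\ \log_q\sum_{e'\leq e}N_{n,e'}(q)\ \leq\ e+O(n\log n).$$
\end{theorem}

\begin{proof}
Suppose that $\Irr(V)$ contains a character of degree at most $q^e$. Lemma \ref{super} c) and (\ref{TS}) give $|T(D)|\leq e$. So $k(V)\leq q^e$ by Theorem \ref{orb}, and the upper bound follows.

For the lower bound, put $b=\lfloor2e/n\rfloor+1$ and $k=\lfloor n/b\rfloor$. Apply Lemma \ref{blocks} to the quotient $\UT(kb,\Fb_q)$ of $N$, with $k$ blocks of size $b$. Then $e-O(n+b^2)\leq E\leq e$ and $A-E=E-b^2+kb$. The lemma gives at least $q^{A-E}$ characters of degree at most $q^E$.
\end{proof}

\begin{rem}\label{open}
Let $0<\al<1/8$, and let $x$ be a nonnegative vector of any length with sum $1$ and $\Es(x)=\al$. Lemma \ref{blocks} gives at least $q^{(\As(x)-\al)n^2-O(n)}$ characters of degree at most $q^{\al n^2+O(n)}$. We expect that the best of these bounds is sharp, but we have not proved it. The upper exponent obtained here in this range is $\min(\al,\frac1{12})$.
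\end{rem}

\section*{Examples}

\begin{example}\label{ex1}
Let $n=8$ and $D=\{(1,4),(2,7),(3,8),(4,5)\}$. Up to transposition, this is the first example of \cite{P}. Here $d(D)=10$, and
$$T(D)=\{(4,7),(4,8),(7,8)\}$$
is a triangle, so $\tau(D)=2$. By \cite{P}, the generic orbits in $V_{D,\vphi}$ depend on one parameter. By \cite{M}, the characters in $\Irr(V_{D,\vphi})$ correspond to the irreducible characters of the Heisenberg group of order $q^3$. Thus $k(V_{D,\vphi})=q^2+q-1$. The largest family consists of special orbits and has $\tau(D)$ parameters.
\end{example}

\begin{example}
Let $n=6$ and $D=\{(1,3),(2,5),(3,4),(4,6)\}$. Then $d(D)=4$, $|S(D)|=6$ and $T(D)=\{(3,5),(5,6)\}$. The basic variety annihilates the ideal $\nx_2$ for the blocks $(1,2,2,1)$, where $E=2$. By Lemmas \ref{super} and \ref{blocks}, all characters in $\Irr(V_{D,\vphi})$ have degree $q^2$, and there are $q^2$ of them.

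The blocks $(m,2m,2m,m)$ correspond to $\al=5/36$, the right end of the horizontal segment in (\ref{Psi}). Beyond this point $\Psi$ strictly decreases. So for every $\eps>0$, the proportion of irreducible characters of degree greater than $q^{(5/36+\eps)n^2}$ tends to zero, although the largest degree is about $q^{n^2/4}$.
\end{example}

\begin{example}
Let $n=2m$ and $D=\{(i,i+m):\ 1\leq i\leq m\}$. Then $T(D)$ is a complete graph on $m$ vertices, so $|T(D)|\sim n^2/8$, while $\tau(D)\sim n^2/16$ and $d(D)\sim n^2/4$. Theorem \ref{ineq} would be false for every $t<1$ if $\tau(D)$ were replaced by $|T(D)|$. This shows why Lemma \ref{lead} c) is needed.
\end{example}

\end{document}
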